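\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SSE}{\mathrm{SSE}}
\newcommand{\OR}{\mathcal{R}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}

\begin{document}

\title{\bf Recovering noisy functional data:\\ the Bayes risk in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sample of curves is recorded with Gaussian noise on a common grid of $p$ points. Factor models recover such curves without smoothing, but they are linear and can miss the optimal error by a power of $p$. We show that the optimal nonlinear rule can itself be learned from the noisy sample. If the curves lie in an unknown class of finite box-counting dimension, then a sample size and a computing time polynomial in $p$ suffice to attain the Bayes risk up to any given negative power of $p$. The signals need not be smooth, independent or of low rank. We also treat autocorrelated errors with unknown parameters. The main step is a polynomial-time density estimator for Gaussian location mixtures whose mixing law has small metric entropy. In particular, every mixture of $k$ Gaussians with identity covariance in $\R^p$ can be learned to $L^1$ error $\varepsilon$ in time polynomial in $k$, $p$ and $1/\varepsilon$, with no condition on its means or weights. The exponents we obtain are very large.
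\end{abstract}

\tableofcontents

\section{Introduction}

Most methods of functional data analysis (FDA) take curves as their input, while instruments deliver finitely many noisy values. An analysis therefore starts by reconstructing the curves, and later steps inherit the error made there. We refer to \citet{rs} for background. For curves $X_1,\ldots,X_T$ on $[0,1]$ and a common grid $\bs=(s_1,\ldots,s_p)$, the observations are
\begin{equation}\label{model}
Y_t=X_t(\bs)+U_t\in\R^p,\qquad 1\le t\le T,
\end{equation}
where $X_t(\bs)=(X_t(s_1),\ldots,X_t(s_p))'$ is the \emph{signal} and the errors $U_t$ are independent $N(0,\Gamma)$ vectors. With $|\cdot|$ the Euclidean norm, we judge a reconstruction by
$$
\SSE=\frac1{pT}\sum_{t=1}^T|\hat X_t(\bs)-X_t(\bs)|^2 .
$$

The traditional approach smooths each curve separately. \citet{sl} and \citet{ymw} pool the sample and smooth its covariance instead; see \citet{yy} for the minimax theory of the related principal components. \citet{hja,hjb} argue that smoothing can be dropped altogether. They note that signals from a finite-dimensional space turn \eqref{model} into a factor model, and they prove that projection onto the leading principal components (PCA) is consistent. The structure of the signal is then learned from the sample, and no smoothness has to be postulated.

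How far can this idea be taken? PCA learns only linear structure. It copes well with a jump that occurs at the same place in every curve. If the place of the jump varies, its error is at least of order $p^{-1/2}$, however many curves are available, although the order $p^{-1}\log p$ is attainable (Section~\ref{s:jump}). The natural target is the error of the \emph{best} fitting operator,
\begin{equation}\label{oracle}
\OR=\inf_{\mathcal F}\frac1{pT}\sum_{t=1}^TE|\mathcal F(Y_t)-X_t(\bs)|^2 .
\end{equation}
Here the signals are held fixed, and $\mathcal F$ ranges over all measurable maps $\R^p\to\R^p$. Thus $\mathcal F$ may be chosen with knowledge of the signals. The competitors include every spline, kernel or wavelet smoother, the best linear predictor, and the posterior mean under any law for the curves.

Imitating this oracle is the compound decision problem of \citet{robbins}. In fixed dimension it is solved by nonparametric maximum likelihood \citep{jz,sg}. The bounds of \citet{sg}, however, contain a power of $\log T$ whose exponent grows linearly with $p$, and a grid for computing the estimator has exponentially many points. Neither is acceptable when $p$ counts the sampling points of a curve.

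We show that both obstacles can be overcome when the signals have small metric entropy, as is the case for any bounded family with finitely many parameters that enter in a H\"older continuous way. The family need not be known. Polynomially many curves and polynomial time then suffice to attain $\OR$ up to a negligible term. The proof rests on a result of independent interest: arbitrary mixtures of Gaussians with identity covariance can be learned in polynomial time. To the best of our knowledge, the previous algorithms for this problem either take quasi-polynomial time \citep{dk20,gkl} or restrict the means \citep{ll,dk24}.

In Section~\ref{s:main} we describe the signal model and state the recovery theorem. The density estimator behind it is discussed in Section~\ref{s:density}. Section~\ref{s:noise} deals with an unknown error covariance, and Section~\ref{s:jump} compares the method with PCA. We conclude in Section~\ref{s:concl}. Technical assumptions and the main proofs are in the Appendix.

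\section{Nonlinear signal representation}\label{s:main}

We choose the unit of measurement so that $\Gamma\succeq I_p$ (Assumption~\ref{a:noise}). The symbol $\|\cdot\|$ denotes the spectral norm. Unless stated otherwise, $C$ and $c$ are positive universal constants, whose values may change from one occurrence to the next.

For $\ell\ge1$, call a subset of $\R^p$ \emph{$\ell$-simple} if it can be partitioned into at most $e^\ell$ Borel sets of diameter at most $\sqrt\ell$. A law is $\ell$-simple if it is concentrated on such a set. The property persists when $\ell$ is increased. It is our only requirement on the signals, and it does not refer to the order of the grid points.

To connect this with function classes, let $\|x\|_{\bs}^2=p^{-1}\sum_ix(s_i)^2$. Suppose that, for some $A\ge2$ and $d\ge1$, a class $\mathcal X$ satisfies
\begin{equation}\label{dim}
\text{$\mathcal X$ is covered by $(A/\varepsilon)^d$ sets of $\|\cdot\|_{\bs}$-diameter $\varepsilon$, for all $0<\varepsilon\le1$.}
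\end{equation}
Taking $\varepsilon=p^{-1/2}$ shows that the discretised class is $\ell$-simple with $\ell$ of order $d\log(Ap)$. Bounded subsets of a finite-dimensional space satisfy \eqref{dim}, so factor models with bounded scores are included. Other examples are H\"older images of a cube, such as parametric time warpings of a H\"older template, and bounded step functions with a bounded number of jumps. For all of them the oracle has a nearly parametric error.

\begin{prop}\label{p:oracle}
If the set of signals is $\ell$-simple, then $\OR\le C\|\Gamma\|\ell/p$.
\end{prop}

\begin{proof}
Pick one point from each part and let $\mathcal F(y)$ be the point nearest to $y$. For a signal $x$, let $z$ be the point picked from its part, and put $r=|\mathcal F(x+U)-x|$. Let $W$ be the maximum of $0$ and of $\langle U,z'-z\rangle/|z'-z|$ over the other points $z'$. Then
$$
r^2\le\ell+2\langle U,\mathcal F(x+U)-z\rangle\le\ell+2W(r+\sqrt\ell),
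$$
so $r\le\sqrt\ell+2W$. The Gaussian maximal inequality gives $EW^2\le C\|\Gamma\|\ell$.
\end{proof}

\subsection{Estimation approach}

Let $G_T$ be the empirical law of the signals and $f$ the density of $G_T*N(0,\Gamma)$. The infimum in \eqref{oracle} is attained by the posterior mean under the prior $G_T$. By Tweedie's formula \citep[see][]{efron} this is
\begin{equation}\label{tweedie}
\mathcal F(y)=y+\Gamma\psi(y),\qquad\psi=\nabla f/f .
\end{equation}
We estimate $f$ from a random subsample of the curves. The steps are outlined here and specified in the Appendix.\medskip

\noindent\underline{{\bf Core algorithm:}}
\begin{enumerate}
\item Split each observation into independent, noisier copies by means of artificial noise.
\item Apply PCA repeatedly to products of copies. Use the result to decide which curves have nearby signals, and average these to get pilot estimates.
\item Sort the curves into cells by their pilot estimates. In each cell estimate the moments of the signal up to order $O(\ell)$, in compressed form.
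\item Convert the moments into an estimate $\hat f$ of $f$.
\item Obtain $\hat\psi$ from difference quotients of $\hat f$ and set $\hat X_t(\bs)=Y_t+\Gamma\hat\psi(Y_t)$.
\end{enumerate}

\begin{theorem}\label{t:main}
Let Assumption~\ref{a:noise} hold with known $\Gamma$. There are a universal constant $C$ and a randomised estimator, depending only on the data and on $\Gamma$, with the following property. If the set $\{X_1(\bs),\ldots,X_T(\bs)\}$ is $\ell$-simple, $p\le e^\ell$ and $T\ge e^{C\ell}$, then the estimator is computed in at most $T^2$ operations and
$$
E\,\SSE\le\OR+\|\Gamma\|^2e^{-\ell}.
$$
\end{theorem}

The signals in Theorem~\ref{t:main} are arbitrary fixed vectors. For random signals we condition on them and insert the Bayes rule for $\mathcal F$ in \eqref{oracle}. The choice $\ell=(d+a)\log(Ap)$ gives the following statement.

\begin{corollary}\label{c:bayes}
Let the $X_t$ be identically distributed, arbitrarily dependent, and with values in a class satisfying \eqref{dim}. If $a\ge1$ and $T\ge(Ap)^{C(d+a)}$, then the estimator of Theorem~\ref{t:main} satisfies
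$$
E\,\SSE\le\frac1pE\big|X_1(\bs)-E[X_1(\bs)\mid Y_1]\big|^2+\|\Gamma\|^2p^{-a}.
$$
\end{corollary}

For independent curves the first term on the right is a lower bound for every estimator, even one that knows the law of the signals. The next result shows that the condition on $T$ in Theorem~\ref{t:main} is sharp apart from the value of $C$.

\begin{prop}
Let $\Gamma=I_p$, $T\ge3$, $\ell=\log T$ and $p\ge C\ell$. For every estimator there is an $\ell$-simple set of signals with $E\,\SSE\ge\OR+1/4$.
\end{prop}

\begin{proof}
Any $T$ points form an $\ell$-simple set, so $\OR\le1/4$ by Proposition~\ref{p:oracle}. If the signals are drawn independently from $N(0,I_p)$, every estimator has mean error at least $1/2$.
\end{proof}

\begin{remark}
The constant $C$ produced by our proof of Theorem~\ref{t:main} is enormous. The theorem establishes what can be learned with polynomial resources. We do not propose the algorithm, in its present form, for use on real data.
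\end{remark}

\subsection{Estimation of the density}\label{s:density}

After whitening we may take $\Gamma=I_p$. Write $\phi$ for the $N(0,I_p)$ density. Steps 1--4 lead to the following result.

\begin{theorem}\label{t:density}
Let $p\le e^\ell$, let $G$ be an unknown $\ell$-simple law, and let $f=\int\phi(\cdot-x)\,G(dx)$. Given $\ell$ and at most $e^{C\ell}$ independent observations from $f$, one can compute in $e^{C\ell}$ operations a function $\hat f$ such that
$$
E\min\{1,\|\hat f-f\|_{L^1}\}\le e^{-\ell}.
$$
The function $\hat f$ can be evaluated at any point in $e^{C\ell}$ operations.
\end{theorem}

Passing to the normalised positive part of $\hat f$ at most doubles the error. With $\ell=2\log(2kp/\varepsilon)$, Markov's inequality gives the case of finite mixtures.

\begin{corollary}\label{c:gmm}
Let $0<\varepsilon<1$. Every mixture $\sum_{j=1}^kw_jN(\mu_j,I_p)$ can be estimated with $L^1$ error at most $\varepsilon$, with probability at least $1-\varepsilon$, using $(2kp/\varepsilon)^{C}$ observations and operations.
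\end{corollary}

Let us compare this with earlier work. For the mixtures of Corollary~\ref{c:gmm}, \citet{dk20} obtain a running time that is quasi-polynomial in $k$. \citet{gkl} also need quasi-polynomial time; under a minimum weight condition they allow mixing laws on $k$ balls of constant radius, which are covered by Theorem~\ref{t:density}. \citet{ll} achieve polynomial time when the means are separated by $(\log k)^{1/2+c}$. \citet{dk24} achieve it for density estimation when all means lie in a single ball of radius $O(\sqrt{\log k})$. Neither restriction is natural for curves, which typically fill a continuum whose diameter is of order $\sqrt p$.

We borrow two ideas from \citet{ll}: moment tensors of logarithmic order are compressed one factor at a time, and closeness of two signals is tested on the difference of the observations. Inserting compressed moments into a Hermite expansion is the approach of \citet{dk24}. Two further arguments remove the restrictions of these papers.

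The first concerns distant signals, whose high moments are too large to be estimated. We truncate the features and use the cross moment of two independent copies. This matrix stays positive semidefinite, whatever the truncation does to distant signals. The truncation level has to grow like $\sqrt m$, where $m$ is the number of retained components. However, the relevant operator is a product of two Hilbert--Schmidt operators, so its singular values decay like $1/m$. Hence one fixed polynomial $m$ works at all orders, also for continuous $G$ (Lemma~\ref{l:chain}).

The second concerns the cells. Without separation they have no sharp boundary. The signal in a cell is only sub-Gaussian, with a large constant, and its Hermite series may diverge. We sum the series by analytic continuation in a strip (Lemma~\ref{l:sum}), which converges geometrically for any value of that constant.

\section{Autocorrelated errors}\label{s:noise}

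In applications $\Gamma$ is unknown. \citet{hja} also point out that it is often not diagonal: the residuals of their temperature data resemble autoregressions. We therefore let the errors of each curve be stationary, with an autocovariance function from a parametric family (Assumption~\ref{a:family}). This covers white noise of unknown variance and ARMA errors of given orders, with parameters in suitable compact sets.

\begin{theorem}\label{t:noise}
Let Assumptions~\ref{a:noise} and~\ref{a:family} hold, with unknown parameter. There are a constant $C$, depending only on $q$ and $b$ in Assumption~\ref{a:family}, and a randomised estimator with the following property. If the set of signals is $\ell$-simple, $p\le e^\ell$ and $T\ge e^{C\ell}$, then the estimator is computed in at most $T^2$ operations and
$$
E\,\SSE\le\OR\Big(1+C\,\OR\log(2p)+\frac Cp\Big)+e^{-\ell}.
$$
\end{theorem}

By Proposition~\ref{p:oracle}, the factor in brackets is $1+O(\log^2p/p)$ under \eqref{dim}. Not knowing the error covariance thus costs nothing to first order. The covariance of the signals may have full rank here. We separate signal from noise through the Fisher information matrix of $f$, which differs from $\Gamma^{-1}$ by a positive semidefinite matrix of trace at most $p\OR$.

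\begin{remark}
Some structure on $\Gamma$ appears to be needed. For Gaussian mixtures with a completely unknown, possibly ill-conditioned, covariance, \citet{dks} prove superpolynomial lower bounds for statistical query algorithms.
\end{remark}

\section{Recovering signals with a moving discontinuity}\label{s:jump}

Let $X_t(s)=1\{s\ge\tau_t\}$, where $\tau_1,\ldots,\tau_T$ take each of the values $s_1<\cdots<s_p$ equally often, and let $\Gamma=I_p$. The factor model estimator has the form
\begin{equation}\label{pca}
\hat X_t(\bs)=\bar Y+\Pi(Y_t-\bar Y),
\end{equation}
where $\bar Y$ is the sample mean and $\Pi$ is an orthogonal projection.

\begin{prop}\label{p:jump}
Let $p\ge2$ and $T\ge25p$. Every estimator of the form \eqref{pca} has $E\,\SSE\ge c/\sqrt p$, even if $\Pi$ and its rank depend on both the data and the signals. If $T\ge(2p)^C$, the estimator of Theorem~\ref{t:main} has $E\,\SSE\le C\log(2p)/p$.
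\end{prop}

A change point method would also do well in this example. Our estimator is not told that the signals are step functions, and its bound remains valid after any unknown rotation of $\R^p$.

\section{Conclusion}\label{s:concl}

A large sample of noisy curves can replace prior knowledge about the signal entirely. For signal classes of finite dimension, linear or not, the Bayes rule can be learned with polynomially many curves and in polynomial time. Three questions remain open. One is to bring the exponents down to practical values. Another is to allow stationary errors without a parametric model. The third is to go beyond Gaussian errors, on which our splitting step depends.

\appendix
\section{Appendix}

\subsection{Technical assumptions}

\begin{assumption}\label{a:noise}
The errors $U_t$ are i.i.d.\ $N(0,\Gamma)$ with $\Gamma\succeq I_p$. The signals are deterministic or independent of the errors.
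\end{assumption}

\begin{assumption}\label{a:family}
We have $\Gamma=\Gamma_\vartheta=(\gamma_\vartheta(i-j))_{i,j\le p}$ for some $\vartheta\in[0,1]^q$, where $(\gamma_\vartheta)$ is a known family of autocovariance functions. For some $b\ge1$ and all $\vartheta,\vartheta'$,
$$
I_p\preceq\Gamma_\vartheta\preceq bI_p,\qquad|\gamma_\vartheta(j)|\le be^{-|j|/b},\qquad\|\Gamma_\vartheta-\Gamma_{\vartheta'}\|\le b|\vartheta-\vartheta'| .
$$
\end{assumption}

We count operations on real numbers. Evaluating an elementary function or $\gamma_\vartheta(j)$, and drawing a normal or uniform variable, each count as one operation. The spectral decomposition of a symmetric $n\times n$ matrix counts as $O(n^3)$ operations.

\subsection{Proofs}

We may increase $\ell$ by a constant factor. Thus we assume that $\ell$ is an integer exceeding a sufficiently large constant, and that $p\le e^\ell$. A procedure is \emph{efficient} if it uses $e^{O(\ell)}$ observations and operations, and its output can be evaluated in $e^{O(\ell)}$ operations. Every stage uses new observations and new artificial noise. A \emph{fresh} pair of signal and observation is one that is independent of those used so far. Probabilities include the randomness of training unless we condition on it. For tensors, $|\cdot|$ is the Euclidean norm of the entries.

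\medskip\noindent\emph{Copies.} We use Gaussian sample splitting, as in \citet{nem}. Let $g_1,\ldots,g_d$ be independent $N(0,I_p)$ vectors with average $\bar g$. The $d$ \emph{copies} of an observation $Y\sim N(x,vI_p)$ are
$$
\xi_j=Y+\sqrt{dv}\,(g_j-\bar g),\qquad1\le j\le d .
$$
Computing covariances shows that they are independent $N(x,dvI_p)$ vectors. For $n\le d$ and a unit tensor $a$, it follows that $E[\xi_1\otimes\cdots\otimes\xi_n]=x^{\otimes n}$ and
\begin{equation}\label{second}
E\langle a,\xi_1\otimes\cdots\otimes\xi_n\rangle^2=\langle a,(xx'+dvI_p)^{\otimes n}a\rangle\le(|x|^2+dv)^n .
\end{equation}
When $v=1$ and $d=2$ we denote the copies by $Y^a$ and $Y^b$.

\medskip\noindent\emph{Hermite tensors.} The symmetric tensors $H_n(y)$ are defined by
$$
e^{\langle x,y\rangle-|x|^2/2}=\sum_{n\ge0}\langle x^{\otimes n},H_n(y)\rangle/n! .
$$
They have mean $x^{\otimes n}$ under $N(x,I_p)$, and $\int\langle M,H_n\rangle^2\phi\le n!\,|M|^2$ for every tensor $M$. If $v=1$ and $n\le d$, then
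\begin{equation}\label{hermite}
E[\xi_1\otimes\cdots\otimes\xi_n\mid Y=y]=H_n(y).
\end{equation}
Indeed, both sides are polynomials in $y$ with the same mean under every $N(x,I_p)$.

\medskip\noindent\emph{Chains.} A \emph{chain} of width $m$ and length $D$ consists of matrices $Q_n\in\R^{pm_{n-1}\times m_n}$, $1\le n\le D$, with orthonormal columns, where $m_0=1$ and $m_n=\min\{m,pm_{n-1}\}$. This is the tensor-train format \citep{os}. Put
$$
V_0=1,\qquad V_n=(V_{n-1}\otimes I_p)Q_n,\qquad\Pi_n=V_nV_n'.
$$
Then $V_n$ is an isometry into $(\R^p)^{\otimes n}$. It is never stored. The \emph{features}
$$
\Phi_0=1,\qquad\Phi_n=V_n'(\xi_1\otimes\cdots\otimes\xi_n)=Q_n'(\Phi_{n-1}\otimes\xi_n)
$$
are computed recursively in $O(nm^2p)$ operations.

\medskip
The first lemma is the basic tool. Note that $G$ may have most of its mass outside the ball of radius $R$.

\begin{lemma}\label{l:chain}
Let $G$ be $\ell$-simple, $v\ge1$, $D\ge1$, $R^2\ge2Dv$ and $0<\delta<1$. Put $m=\lceil4^De^{3\ell}\delta^{-4}\rceil$. With $m^{O(1)}$ operations and observations from $G*N(0,vI_p)$, one can compute a chain of width $m$ and length $D$ such that, with probability at least $1-D\delta$,
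$$
\Big|(I-\Pi_n)\int w(x)\,x^{\otimes n}\,G(dx)\Big|\le3n\delta R^n\|w\|_{L^2(G)}
$$
for all $n\le D$ and all $w\in L^2(G)$ that vanish outside $\{|x|\le R\}$.
\end{lemma}

\begin{proof}
Suppose that $Q_1,\ldots,Q_{n-1}$ have been constructed, and condition on them. Split an observation into $2D$ copies and put
$$
F=R^{-n}\,\Phi_{n-1}\otimes\xi_n,\qquad F^\circ=F\,1\{|F|\le B\},\qquad B=2^D\sqrt{mp}/\delta .
$$
Define $\tilde F^\circ$ in the same way from $\xi_{D+1},\ldots,\xi_{D+n}$. Let $\hat\Sigma$ be the symmetrised average of $F^\circ(\tilde F^\circ)'$ over $\lceil B^4\delta^{-5}\rceil$ observations. The columns of $Q_n$ are eigenvectors for the $m_n$ largest eigenvalues of $\hat\Sigma$. Since $p,D,B,1/\delta\le m$, the cost is $m^{O(1)}$.

\emph{Truncation.} Write $E_x$ for expectation given the signal $x$, and let $|x|\le R$. By \eqref{second}, $E_x\langle a,F\rangle^2\le2^D$ for unit vectors $a$, and hence $E_x|F|^2\le2^Dmp$. The inequalities of Cauchy--Schwarz and Markov, applied in each direction $a$, give
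\begin{equation}\label{trunc}
|E_xF-E_xF^\circ|\le2^{D/2}\,(2^Dmp/B^2)^{1/2}=\delta .
\end{equation}

\emph{Singular values.} Let $\xi=(\xi_1,\ldots,\xi_n)$ have conditional density $\pi_x$ and marginal density $\pi$. Let $(A_i)$ be the partition in the definition of simplicity. For $x,z\in A_i$,
$$
\int\pi_x^2/\pi_z=\exp\{n|x-z|^2/(2Dv)\}\le e^\ell .
$$
Since $\pi\ge\int_{A_i}\pi_z\,G(dz)$, Jensen's inequality gives $\int\pi_x^2/\pi\le e^\ell/G(A_i)$ for $x\in A_i$. Therefore $\iint(\pi_x^2/\pi)\,d\xi\,G(dx)\le e^{2\ell}$. This integral is the squared Hilbert--Schmidt norm of the map $w\mapsto E[w(X)\mid\xi]$ from $L^2(G)$ to $L^2(\pi)$. The map $g\mapsto E[g(\xi)F^\circ]$ on $L^2(\pi)$ has squared Hilbert--Schmidt norm $E|F^\circ|^2\le B^2$. Their composition is
$$
\mathcal Aw=\int w(x)\,E_xF^\circ\,G(dx),
$$
which thus has nuclear norm at most $Be^\ell$. Its $(m+1)$-th singular value is at most
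$$
Be^\ell/m=2^De^\ell\sqrt{p/m}\,/\delta\le\delta .
$$

\emph{Sampling error.} By conditional independence of the copies, $E\hat\Sigma=\mathcal A\mathcal A^*$. Each summand of $\hat\Sigma$ has Frobenius norm at most $B^2$. By Chebyshev's inequality, $\|\hat\Sigma-\mathcal A\mathcal A^*\|\le\delta^2$ with probability at least $1-\delta$. On this event the discarded eigenvalues of $\hat\Sigma$ are at most $2\delta^2$ by Weyl's inequality, so $\|(I-Q_nQ_n')\mathcal A\|^2\le3\delta^2$. Together with \eqref{trunc} this gives
\begin{equation}\label{step}
\Big|(I-Q_nQ_n')(V_{n-1}\otimes I_p)'\int w(x)(x/R)^{\otimes n}G(dx)\Big|\le3\delta\|w\|_{L^2(G)}
\end{equation}
for all $w$ that vanish outside the ball.

\emph{Induction.} Let $\epsilon_n$ be the supremum of $|(I-\Pi_n)\int w(x)(x/R)^{\otimes n}G(dx)|$ over such $w$ of norm at most one. We have $\epsilon_0=0$ and
$$
I-\Pi_n=(I-\Pi_{n-1})\otimes I_p+(V_{n-1}\otimes I_p)(I-Q_nQ_n')(V_{n-1}\otimes I_p)' .
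$$
By \eqref{step} the second term contributes at most $3\delta$. Expanding the last tensor factor in coordinates, the square of the contribution of the first term is at most
$$
\epsilon_{n-1}^2\sum_{i=1}^p\int w(x)^2(x_i/R)^2G(dx)\le\epsilon_{n-1}^2 .
$$
Hence $\epsilon_n\le\epsilon_{n-1}+3\delta$.
\end{proof}

\begin{lemma}\label{l:test}
Let $G$ be $\ell$-simple, $1\le v\le4$ and $C_1=9e^{35}$. From observations of $G*N(0,vI_p)$ one can efficiently construct a randomised test such that, for a fresh pair $(X,Y)$,
$$
P(Y\text{ is rejected},\ |X|^2\le\ell)+P(Y\text{ is accepted},\ |X|^2>C_1\ell)\le e^{-\ell}.
$$
\end{lemma}

\begin{proof}
We start with a small ball inequality. A nondegenerate normal variable $N$ with mean $1$ has density at most $1/2$ on $[-1/2,1/2]$, whatever its variance. Hence $E|N|^{-1/2}\le\sqrt2+\sqrt2<3$. By scaling, $E|N|^{-1/2}\le3|EN|^{-1/2}$ for every normal $N$. Let $\Theta$ be a multilinear form and let $\xi_1,\ldots,\xi_D$ be independent normal vectors with mean $x$. Integrating out one argument at a time gives
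\begin{equation}\label{small}
E|\Theta(\xi_1,\ldots,\xi_D)|^{-1/2}\le3^D|\Theta(x,\ldots,x)|^{-1/2}.
\end{equation}

For each $R=2^j\sqrt{C_1\ell}$, $1\le j\le3\ell$, apply Lemma~\ref{l:chain} with $D=\ell$ and $\delta=e^{-3\ell}$. The width is $m\le e^{17\ell}$, independently of $R$. Split $Y$ into $2\ell$ copies. Reject if $|Y|>e^{2\ell}$, or if for some $R$ the corresponding feature satisfies $|\Phi_\ell|>e^{-8\ell}R^\ell$.

By Markov's inequality, $P(|Y-X|>e^{2\ell}/2)\le16e^{-3\ell}$. Outside this event the first rule rejects if $|X|>2e^{2\ell}$, and it does not reject if $|X|^2\le\ell$. Every remaining $x$ with $|x|^2>C_1\ell$ lies in one of the shells $R/2<|x|\le R$. Now fix $R$.

If $|x|^2\le\ell$, then $E_x|\Phi_\ell|^2\le m(9\ell)^\ell$ by \eqref{second}. So the rule for $R$ rejects with probability at most $e^{33\ell}(9\ell/R^2)^\ell\le e^{-2\ell}$.

Next suppose that the conclusion of Lemma~\ref{l:chain} holds. Let $S_i$ be the set of points $x$ of the part $A_i$ that lie in the shell and satisfy $|V_\ell'x^{\otimes\ell}|<(R/4)^\ell$. For $x,z\in S_i$ we have $\langle x,z\rangle\ge R^2/4-\ell/2\ge R^2/9$. Consequently
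$$
(R/3)^\ell G(S_i)\le\Big|\int_{S_i}x^{\otimes\ell}G(dx)\Big|\le(R/4)^\ell G(S_i)+3\ell\delta R^\ell G(S_i)^{1/2}.
$$
It follows that $G(S_i)\le36\ell^29^\ell\delta^2$ and $\sum_iG(S_i)\le e^{-2\ell}$. For any other $x$ in the shell, apply \eqref{small} to the component of $\Phi_\ell$ in the direction of $V_\ell'x^{\otimes\ell}$. By Markov's inequality,
$$
P_x(|\Phi_\ell|\le e^{-8\ell}R^\ell)\le3^\ell2^\ell e^{-4\ell}\le e^{-2\ell}.
$$
The total error probability is at most $16e^{-3\ell}+3\ell(\ell\delta+3e^{-2\ell})\le e^{-\ell}$.
\end{proof}

The pilot estimate averages over neighbours, like the non-local means of \citet{bcm}, but it finds them with the test of Lemma~\ref{l:test}.

\begin{lemma}\label{l:pilot}
Let $G$ be $\ell$-simple and $C_2=10C_1$. From observations of $G*N(0,I_p)$ one can efficiently construct a randomised map $\tilde x_\ell$ such that, for a fresh pair $(X,Y)$,
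$$
P(|\tilde x_\ell(Y^a)-X|^2>C_2\ell)\le e^{-\ell}.
$$
\end{lemma}

\begin{proof}
The difference of two independent signals has a $4\ell$-simple law. Train the test of Lemma~\ref{l:test} on differences of first copies, with $v=4$ and with $9\ell$ in place of $\ell$. Take $N=\lceil e^{6\ell}\rceil$ further observations $Y_j$, with signals $X_j$. Let $\mathcal I$ be the set of $j$ for which $Y^a-Y_j^a$ is accepted. Let $\tilde x_\ell(Y^a)$ be the average of $Y_j^b$ over $\mathcal I$, or zero if $\mathcal I$ is empty.

Let $\nu$ be the number of $X_j$ in the same part as $X$. Given $X\in A_i$, it is binomial with parameters $N$ and $G(A_i)$, so that $(1+\nu)^{-1}$ has conditional mean at most $1/(NG(A_i))$. Therefore
\begin{equation}\label{count}
E(1+\nu)^{-1}\le e^\ell/N,
\end{equation}
and $P(\nu<e^{3\ell})\le2e^{-2\ell}$. With probability at least $1-Ne^{-9\ell}$ none of the $N$ decisions is wrong. In that case $|\mathcal I|\ge\nu$, and $|X_j-X|^2\le9C_1\ell$ for all $j\in\mathcal I$. The errors $Y_j^b-X_j$ are independent of $\mathcal I$. Given $\mathcal I$ with $|\mathcal I|\ge e^{3\ell}$, their average has norm larger than one with probability at most $2p/|\mathcal I|\le2e^{-2\ell}$. Outside these events, whose probabilities sum to less than $e^{-\ell}$, the error is at most $\sqrt{9C_1\ell}+1$.
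\end{proof}

The next lemma applies the classical method of summing a power series after a conformal change of variable.

\begin{lemma}\label{l:sum}
Let $\omega>0$, $\varrho=\tanh(\pi/(4\omega))$ and $D\ge1$. There are explicit numbers $\beta_0,\ldots,\beta_D\in[0,1]$ such that, for all $x\in\R^p$,
$$
\Big\|\phi(\cdot-x)-\phi\sum_{n=0}^D\frac{\beta_n}{n!}\langle x^{\otimes n},H_n\rangle\Big\|_{L^1}\le\frac{\varrho^{D}}{1-\varrho}\,e^{\omega^2|x|^2/2}.
$$
\end{lemma}

\begin{proof}
For $\zeta\in\mathbb C$ put
$$
F_\zeta(y)=\phi(y)e^{\zeta\langle x,y\rangle-\zeta^2|x|^2/2}=\phi(y)\sum_{n\ge0}\frac{\zeta^n}{n!}\langle x^{\otimes n},H_n(y)\rangle .
$$
Then $F_1=\phi(\cdot-x)$, and a Gaussian integral gives $\|F_\zeta\|_{L^1}=e^{(\operatorname{Im}\zeta)^2|x|^2/2}$. The function $\zeta(u)=(4\omega/\pi)\operatorname{artanh}u$ maps the unit disc onto the strip $|\operatorname{Im}\zeta|<\omega$, with $\zeta(0)=0$ and $\zeta(\varrho)=1$. Expand $F_{\zeta(u)}(y)=\sum_ja_j(y)u^j$. Cauchy's formula on circles of radius tending to one yields $\|a_j\|_{L^1}\le e^{\omega^2|x|^2/2}$. Hence $F_1-\sum_{j\le D}a_j\varrho^j$ obeys the stated bound.

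The sum $\sum_{j\le D}a_j\varrho^j$ has the stated form, with $\beta_n$ the value at $\varrho$ of the Taylor polynomial of degree $D$ of $\zeta(u)^n$. The Taylor coefficients of $\zeta$ are nonnegative, so $0\le\beta_n\le\zeta(\varrho)^n=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:density}]
Put $C_3=16C_2$ and $\omega=C_3^{-1/2}$. Let $D=C_4\ell$, where the universal integer $C_4\ge1$ is so large that $\varrho^D/(1-\varrho)\le e^{-2\ell}$ in Lemma~\ref{l:sum}. For an integer $\lambda\ge4$ put
$$
J=\lambda D,\qquad R^2=C_3J,\qquad\Lambda=(2eC_3\lambda)^{D/2},\qquad N=\lceil\Lambda^{20}\rceil,\qquad K=\lceil e^{2\ell}\rceil .
$$
Since $\log\Lambda$ grows only logarithmically with $\lambda$, we can fix a universal $\lambda$ such that
\begin{equation}\label{close}
Ne^{-J}\le e^{-\ell}.
\end{equation}
Then $J=O(\ell)$ and $e^{10D}\le\Lambda=e^{O(\ell)}$. In particular, $3K(D+1)^2\le\Lambda$ and $4^De^{3\ell}\le\Lambda$. As $2R^2\ge D$, we also have
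\begin{equation}\label{Lambda}
\frac{(2R^2)^n}{n!}\le\frac{(2R^2)^D}{D!}\le\Lambda^2,\qquad0\le n\le D .
\end{equation}

\emph{Step 1: cells.} Construct the maps $\tilde x_j$ of Lemma~\ref{l:pilot} for $\ell\le j\le J$. Obtain centres $c_1,\ldots,c_K$ by applying $\tilde x_{3\ell}$ to the first copies of $K$ new observations. We combine the pilot estimates in the manner of \citet{lepski}. Let $\iota=\iota(Y^a)$ be the smallest $i$ such that
$$
|c_i-\tilde x_j(Y^a)|\le3\sqrt{C_2j}\qquad\text{for all }\ell\le j\le J,
$$
and let $\iota=0$ if there is none.

Consider a fresh pair $(X,Y)$. With probability at least $1-2e^{-\ell}$, each centre is within $\sqrt{3C_2\ell}$ of its own signal. By \eqref{count}, one of these signals lies in the same part as $X$ with probability at least $1-e^{-\ell}$. On both events some centre is within $2\sqrt{C_2\ell}$ of $X$. Lemma~\ref{l:pilot} and the triangle inequality now give
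\begin{equation}\label{cells}
P(\iota=0)\le5e^{-\ell},\qquad P(\iota\ne0,\ |X-c_\iota|^2>C_3j)\le e^{-j}\quad(\ell\le j\le J).
\end{equation}
Let $\mathcal T$ denote the trained maps together with the centres, and define
\begin{align*}
w_i(x)&=P(\iota=i\mid X=x,\mathcal T)\,1\{|x-c_i|\le R\},\\
f_i&=\int w_i(x)\phi(\cdot-x)\,G(dx),\qquad M_{in}=\int w_i(x)(x-c_i)^{\otimes n}G(dx).
\end{align*}
Since $\sum_iw_i\le1$, it follows from \eqref{cells} that
\begin{equation}\label{err1}
E\Big\|f-\sum_if_i\Big\|_{L^1}\le6e^{-\ell}
\end{equation}
and that
$$
E\sum_i\int w_i(x)e^{\omega^2|x-c_i|^2/2}G(dx)\le e^{\ell/2}+\sum_{j=\ell}^{J-1}e^{(j+1)/2}e^{-j}\le e^\ell .
$$
Lemma~\ref{l:sum} and the choice of $D$ therefore yield
\begin{equation}\label{err2}
E\sum_i\Big\|f_i(c_i+\cdot)-\phi\sum_{n=0}^D\frac{\beta_n}{n!}\langle M_{in},H_n\rangle\Big\|_{L^1}\le e^{-\ell}.
\end{equation}
Replacing $M_{in}$ by another tensor $M$ changes the expansion by at most $|M-M_{in}|/\sqrt{n!}$ in $L^1$.

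\emph{Step 2: compression.} Given $\mathcal T$, apply Lemma~\ref{l:chain} for each $i$ to new observations $Y^b-c_i$, with $v=2$, radius $R$ and $\delta=\Lambda^{-3}$. The width is $m\le\Lambda^{14}$. Denote the resulting objects by $V_{in}$, $\Pi_{in}$ and $\Phi_{in}$. All $K$ chains succeed with probability at least $1-KD\delta\ge1-e^{-\ell}$. In that case, by \eqref{Lambda},
\begin{equation}\label{err3}
\sum_{i,n}\frac{|(I-\Pi_{in})M_{in}|}{\sqrt{n!}}\le3K(D+1)D\,\delta\Lambda\le\Lambda^{-1}.
\end{equation}

\emph{Step 3: moments.} Take $N$ new observations. Let $\hat\mu_{in}$ be the average of $1\{\iota(Y^a)=i\}\Phi_{in}$, where the feature is computed from $2D$ copies of $Y^b-c_i$. Let $\tilde\mu_{in}$ be the same average with the additional factor $1\{|X-c_i|\le R\}$ in each term. By \eqref{cells} and \eqref{close}, we have $\hat\mu_{in}=\tilde\mu_{in}$ for all $i,n$ with probability at least $1-e^{-\ell}$.

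The copies $Y^a$ and $Y^b$ are independent given $X$. Hence, given $\mathcal T$ and the chains, $\tilde\mu_{in}$ has mean $V_{in}'M_{in}$. By \eqref{second} its mean squared error is at most $m(2R^2)^n/N$. Thus
\begin{equation}\label{err4}
E\sum_{i,n}\frac{|V_{in}\tilde\mu_{in}-\Pi_{in}M_{in}|}{\sqrt{n!}}\le K(D+1)\Lambda\sqrt{m/N}\le\Lambda^{-1}.
\end{equation}
Since $|M_{in}|\le R^n$, we also get $E|\tilde\mu_{in}|\le2\Lambda\sqrt{n!}$.

\emph{Step 4: evaluation.} Draw and store $N$ independent sets $(g_1,\ldots,g_D)$ of standard normal vectors. For $y\in\R^p$, each set gives $D$ copies of $y$ with $v=1$. Let $\bar\Phi_{in}(y)$ be the average of the $N$ corresponding features. Our estimator is
$$
\hat f(y)=\sum_{i=1}^K\phi(y-c_i)\sum_{n=0}^D\frac{\beta_n}{n!}\big\langle\hat\mu_{in},\bar\Phi_{in}(y-c_i)\big\rangle .
$$
By \eqref{hermite}, $\bar\Phi_{in}(y)$ has conditional mean $V_{in}'H_n(y)$. For a fixed vector $\mu$, \eqref{second} with $x=0$ gives $E\int\langle\mu,\bar\Phi_{in}-V_{in}'H_n\rangle^2\phi\le D^n|\mu|^2/N$. As $D^n/n!\le\Lambda^2$,
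\begin{equation}\label{err5}
E\sum_{i,n}\frac1{n!}\big\|\phi\,\langle\tilde\mu_{in},\bar\Phi_{in}-V_{in}'H_n\rangle\big\|_{L^1}\le\frac{2K(D+1)\Lambda^2}{\sqrt N}\le\Lambda^{-1}.
\end{equation}

Outside an event of probability $2e^{-\ell}$, the error $\|\hat f-f\|_{L^1}$ is at most the sum of the five quantities bounded in \eqref{err1}--\eqref{err5}. Hence $E\min\{1,\|\hat f-f\|_{L^1}\}\le12e^{-\ell}$. All steps are efficient. Running them with $2\ell$ in place of $\ell$ proves the theorem.
\end{proof}

We now pass from the density to its logarithmic derivative. Let $e_i$ be the $i$-th unit vector and $0<h\le1/2$. Put
$$
\psi_i^h(y)=\frac1h\Big(\frac{f(y+he_i)}{f(y)}-1\Big).
$$
Define $\hat\psi_i$ by the same formula with $\hat f$ in place of $f$, clipped to $[-1/h,1/h]$, and set it to zero where $\hat f=0$.

\begin{lemma}\label{l:score}
Let $Y=X+U$ have density $f$, where $U\sim N(0,\Gamma)$ is independent of $X$ and $\Gamma\succeq I_p$. Then $E|\psi^h(Y)-\psi(Y)|^2\le ph^2$. If $\hat f$ is independent of $Y$ and $E\min\{1,\|\hat f-f\|_{L^1}\}\le h^6$, then $E|\hat\psi(Y)-\psi(Y)|^2\le Cph^2$.
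\end{lemma}

\begin{proof}
The variable $W=(\Gamma^{-1}U)_i$ is centred normal with variance $v\le1$. We have $\psi_i(Y)=-E[W\mid Y]$ and
$$
r:=f(Y+he_i)/f(Y)=E[e^{-hW-h^2v/2}\mid Y].
$$
Jensen's inequality gives $E\psi_i^4\le3$, $Er^2\le e$ and
$$
E(\psi_i^h-\psi_i)^2\le(e^{h^2v}-1-h^2v)/h^2\le h^2 .
$$
Given $\hat f$, both $|\hat f-f|(Y)/f(Y)$ and $|\hat f-f|(Y+he_i)/f(Y)$ have mean $\|\hat f-f\|_{L^1}$. So the event $\Omega$ that one of them exceeds $h^2$ has probability at most $2h^4$. Outside $\Omega$, the unclipped estimate differs from $\psi_i^h$ by at most $2h(1+r)$. Clipping adds at most $|\psi_i|1\{|\psi_i|>1/h\}$ to the distance from $\psi_i$, and this term has second moment at most $3h^2$. Finally, $E[(1/h+|\psi_i|)^21_\Omega]\le Ch^2$ by the Cauchy--Schwarz inequality. Summing over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose first that we have an i.i.d.\ sample from $f=G_T*N(0,\Gamma)$, and put $h=e^{-3\ell}$. The map $\Gamma^{-1/2}$ is a contraction, so the whitened signals are $\ell$-simple. Apply Theorem~\ref{t:density} with $18\ell$ in place of $\ell$ and transform back, which preserves the $L^1$ error. By \eqref{tweedie} and Lemma~\ref{l:score}, a fresh pair satisfies
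$$
\frac1pE|Y+\Gamma\hat\psi(Y)-X|^2=\OR+\frac1pE|\Gamma(\hat\psi-\psi)(Y)|^2\le\OR+C\|\Gamma\|^2h^2 .
$$
Let $e^{C'\ell}$ bound the number $N$ of observations and the number of operations that are needed.

In model \eqref{model} we run this procedure with the largest integer $\ell_T$ such that $e^{(2C'+10)\ell_T}\le T$. If the constant in the theorem is large enough, then $\ell_T$ exceeds both $\ell$ and the constant required above. We may therefore assume that $\ell=\ell_T$. Training and $T$ evaluations take at most $T^2$ operations.

The training sample is $Y_{t_1},\ldots,Y_{t_N}$, with independent uniform indices $t_j$. Let $t_0$ be one more such index. Then $E\,\SSE$ is the mean of $p^{-1}|\hat X_{t_0}(\bs)-X_{t_0}(\bs)|^2$. Giving each repeated index a new error vector produces $N+1$ i.i.d.\ pairs from the model above. This changes nothing unless two indices coincide. That event has probability at most $(N+1)^2/T\le4e^{-10\ell}$ and is independent of $U_{t_0}$. Since the coordinates of $\hat\psi$ are bounded by $1/h$, it contributes at most $4e^{-10\ell}(2\|\Gamma\|+2\|\Gamma\|^2h^{-2})$. The total excess over $\OR$ is below $\|\Gamma\|^2e^{-\ell}$.
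\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:noise}]
Constants may now depend on $q$ and $b$. By the subsampling argument of the previous proof, it suffices to give an efficient procedure for an i.i.d.\ sample from $f=G_T*N(0,\Gamma)$. Put $h=e^{-3\ell}$. Choose a grid in $[0,1]^q$ with $e^{O(\ell)}$ points and mesh so fine that one of its points $\vartheta_0$ satisfies $\|\Gamma_{\vartheta_0}-\Gamma\|\le h$.

\emph{Candidates.} For each grid point, run the density estimator with parameter $19\ell$ as if the error covariance were $\Gamma_\vartheta-hI_p$. Denote the clipped difference quotients by $\hat\psi^\vartheta$. For $\vartheta_0$, write $U=U'+\eta$ with independent terms, where $U'\sim N(0,\Gamma_{\vartheta_0}-hI_p)$. Then $\eta$ is centred normal with covariance at most $2hI_p$, and
$$
P(|\eta|>1)\le2^{p/2}e^{-1/(8h)}\le\exp(-e^\ell).
$$
Replacing $\eta$ by $\eta1\{|\eta|\le1\}$ therefore changes both $f$ and the law of the training sample by at most $e^{-20\ell}$ in total variation. After whitening, the law of $X+\eta1\{|\eta|\le1\}$ is $4\ell$-simple. Theorem~\ref{t:density} and Lemma~\ref{l:score} give $E|\hat\psi^{\vartheta_0}-\psi|^2\le Cph^2$. Here and below, functions are evaluated at a fresh $Y$.

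\emph{Selection.} We use a discrete version of the score matching identity of \citet{hyv}. For a fixed bounded $g:\R^p\to\R^p$, a change of variables gives
$$
E|g-\psi^h|^2-E|\psi^h|^2=E\sum_{i=1}^p\Big(g_i(Y)^2-\frac2h\big(g_i(Y-he_i)-g_i(Y)\big)\Big).
$$
For each candidate the sum on the right is bounded by $5p/h^2$. With $e^{O(\ell)}$ new observations we can thus estimate all these expectations with a maximal error of mean at most $h^2$. Let $\hat\psi$ be the candidate with the smallest estimate. By Lemma~\ref{l:score}, $E|\hat\psi-\psi|^2\le Cph^2$.

\emph{The error covariance.} Write $\|\cdot\|_1$ for the nuclear norm, and let $\mathcal J=E\psi\psi'$. From $\psi=-E[\Gamma^{-1}U\mid Y]$ we obtain
$$
\Gamma^{-1}-\mathcal J=\Gamma^{-1}E[\mathrm{Var}(X\mid Y)]\Gamma^{-1}.
$$
Hence $\mathcal J\preceq I_p$ and $\|\Gamma^{-1}-\mathcal J\|_1\le p\OR$. Let $\hat{\mathcal J}$ be the average of $\hat\psi\hat\psi'$ over $e^{O(\ell)}$ new observations. We have $\|\hat\psi\hat\psi'-\psi\psi'\|_1\le|\hat\psi-\psi|(|\hat\psi|+|\psi|)$, and $|\hat\psi|\le\sqrt p/h$. With enough observations, therefore, $E\|\hat{\mathcal J}-\mathcal J\|_1\le Cph$.

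Let $\hat\Gamma$ minimise $\|\Gamma_\vartheta^{-1}-\hat{\mathcal J}\|_1$ over the grid. Put $\Delta=\hat\Gamma-\Gamma$ and $u=\|\Delta\|_1/p$. Comparison with $\vartheta_0$ shows that
$$
u\le b^2\big(2\OR+2\|\hat{\mathcal J}-\mathcal J\|_1/p+h\big).
$$
Since also $u\le b$, we get $Eu\le C(\OR+h)$ and $Eu^2\le C(\OR^2+h)$.

The matrix $\Delta$ is Toeplitz. Let $\Delta_j$, $|j|<p$, be its entry at lag $j$. Taking the trace against a shift matrix gives $(p-|j|)|\Delta_j|\le pu$. We use this for $|j|\le\min\{p/2,b\log(2p)\}$, and the exponential decay in Assumption~\ref{a:family} for the other lags. This yields $\|\Delta\|\le\sum_j|\Delta_j|\le C(u\log(2p)+1/p)$. Consequently
$$
\frac1pE\operatorname{tr}\Delta^2\le E[u\|\Delta\|]\le C\,\OR\Big(\OR\log(2p)+\frac1p\Big)+Ch\log(2p).
$$

\emph{The estimator.} We use $Y+\hat\Gamma\hat\psi(Y)$. Its risk exceeds $\OR$ by
$$
\frac1pE|\hat\Gamma\hat\psi-\Gamma\psi|^2\le\frac{2b^2}pE|\hat\psi-\psi|^2+\frac2pE\operatorname{tr}(\Delta\mathcal J\Delta)\le Ch^2+\frac2pE\operatorname{tr}\Delta^2 .
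$$
Since $p\le e^\ell$, the terms containing $h$ sum to at most $e^{-\ell}/2$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:jump}]
There are only $p$ distinct signals. The upper bound thus follows from Theorem~\ref{t:main} and Proposition~\ref{p:oracle} with $\ell=\log(2p)$.

For the lower bound, let $\mathbf X$ be the $p\times T$ matrix of signals. Let $\mathbf X^c$ and $\mathbf U^c$ be the matrices of signals and errors after subtracting their sample means. If $\Pi$ has rank $L$, then by orthogonality
$$
pT\,\SSE\ge\|\Pi\mathbf U^c\|_F^2+\|(I-\Pi)\mathbf X^c\|_F^2 .
$$
The singular values of $\mathbf U^c$ are distributed as those of a standard normal $p\times(T-1)$ matrix. The smallest one exceeds $\sqrt{T-1}-\sqrt p-z$ with probability at least $1-e^{-z^2/2}$ \citep[Theorem~II.13]{ds}. Taking $z=\sqrt2$, the first term is at least $LT/4$ for all $\Pi$, with probability at least $1/2$.

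The matrix $(I-\Pi)\mathbf X^c$ differs from $\mathbf X$ by a matrix of rank at most $L+1$. The distinct columns of $\mathbf X$ form a triangular matrix of ones, so the $j$-th squared singular value of $\mathbf X$ is
$$
\frac{T/p}{4\sin^2\big((2j-1)\pi/(4p+2)\big)}\ge\frac{Tp}{\pi^2j^2}.
$$
By the Eckart--Young theorem, with probability at least $1/2$,
$$
p\,\SSE\ge\frac L4+\frac p{\pi^2}\sum_{j=L+2}^p\frac1{j^2}\ge c\sqrt p .\qedhere
$$
\end{proof}

\end{document}
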